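\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\Vert\,#2)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\range}{range}

\title{Rich Lines and Rich Flats in Unbounded Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
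Incidence bounds improve when a point set has no large low-dimensional part, but the known bounds on the number of lines with at least $r$ points remain nearly quadratic when $r$ is fixed and the dimension grows.
We determine the correct exponent in this regime.
If $n$ points in a complex space of any dimension have at most $s$ points in each flat of dimension below $\exp((\log\log n)^r)$, then they determine at most $n^{r/(r-1)+o(1)}\, s^{(r-2)/(r-1)}$ such lines.
Both exponents are optimal, even for real points.
The bound is a special case of a theorem on arbitrary point patterns:
for every representable matroid of rank $m$, the largest possible number of flats spanned by a copy of the matroid is $n^{\tau+o(1)}\, s^{m-\tau}$, where $\tau$ is the fractional packing number of its cocircuits.
Nothing is assumed about the coefficients of the linear dependencies.
The proof combines the maximization of an entropy with the minimization of a sum of log-determinants.
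\end{abstract}

\section{Introduction}
\label{sec:introduction}

Bounds on the number of $r$-rich lines, that is, lines containing at least $r$ of $n$ given points, are basic tools of combinatorial geometry.
In the real and complex plane there are $O(n^2/r^3+n/r)$ such lines \citep{ST83,To15}.
One expects fewer when the points are spread over many dimensions, and \citet{GK15} confirmed this in real three-dimensional space.
\citet{DG15} took up the general problem of bounding the number of rich lines in sets without a large low-dimensional subset.
They showed that a set in $\C^d$ with many more than $n^2/r^d$ rich lines has a large part in a hyperplane, and \citet{HS16} and \citet{Za16} improved the power of $r$.
These results are informative when $r$ is large compared with $d$.
For fixed $r$ and large $d$, the available tool is the rank bound for design matrices of \citet{BDWY13} and \citet{DSW14}, which underlies recent work such as \citet{Dv26} and \citet{KL26}.
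It shows that $n^{2-c}$ lines with three points force many points into a flat of dimension $O(n^c)$.
If only flats of dimension $n^{o(1)}$ are known to contain few points, it does not rule out $n^{2-o(1)}$ rich lines.

We consider fixed $r$ and unrestricted $d$.
A simple example indicates what to expect.
Take linearly independent vectors $e_{b,i}$, where $1\le b\le r$ and $1\le i\le q$.
For every choice of $(i_1,\dots,i_r)$, the points
\begin{equation}
\label{example}
\sum_{b\ne a}(a-b)\, e_{b,i_b},\qquad a=1,\dots,r,
\end{equation}
are collinear.
The $a$-th point does not depend on $i_a$, so there are only $n=r\,q^{r-1}$ points, while there are $q^r$ lines.
A flat of dimension $j$ contains $O(j^{r-1})$ of the points.
Thus a set with no large low-dimensional part can have on the order of $n^{r/(r-1)}$ rich lines.

We prove that the exponent $r/(r-1)$ cannot be exceeded, and we find the optimal dependence on the number of points in a low-dimensional flat.
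The same argument determines the exponent for every finite pattern of linear dependencies.
The answer is the value of a linear program attached to the pattern, as in the theorems of \citet{Al81} and \citet{FK98} on the number of copies of a graph or hypergraph.
In their setting, the way in which copies share vertices is given.
Here the main task is to show that shared building blocks, such as the vectors $e_{b,i}$ in \eqref{example}, exist at all.

Section \ref{sec:patterns} introduces patterns and their exponents.
The method is outlined in Section \ref{sec:method} and the results are stated in Section \ref{sec:theory}.
Section \ref{sec:application} specializes them to rich lines and other classical patterns.
All proofs are in the Appendix.

\section{High-dimensional point sets with many rich flats}
\label{sec:patterns}

Let $P$ be a set of at most $n$ points in a complex projective space.
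We represent the points by pairwise non-proportional unit vectors in $\C^d$.
A flat of rank $j$ is a $j$-dimensional linear subspace of $\C^d$.
Affine point sets are included by adding a homogenizing coordinate, in which case a flat of rank $j$ has affine dimension $j-1$.

\subsection{Patterns}

A pattern is a simple matroid $M$ of rank $m$ on $[k]=\{1,\dots,k\}$ that is representable over $\C$ \citep[see][]{Ox11}.
A copy of $M$ in $P$ is a tuple $(z_1,\dots,z_k)\in P^k$ whose linearly independent subtuples are indexed exactly by the independent sets of $M$.
An $M$-flat is the span of a copy.
We denote the number of $M$-flats by $N_M(P)$.
For example, if $M$ is the uniform matroid of rank $2$ on $r$ elements, then the $M$-flats are the $r$-rich lines.
Different copies may be projectively inequivalent: the points on a rich line can have any cross-ratios.

\subsection{The exponent of a pattern}

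The cocircuits $C$ of $M$ are the complements of its hyperplanes.
In any representation of $M$, they are the minimal non-empty sets on which a linear form can be non-zero while vanishing on all other elements.
By linear programming duality,
\begin{equation}
\label{tau}
\begin{aligned}
\tau
&\;=\; \min\Big\{\sum_{a=1}^k\theta_a:\ \theta_a\ge0,\ \ \sum_{a\in C}\theta_a\ge1\text{ for all cocircuits } C\Big\}\\
&\;=\; \max\Big\{\sum_{C}u_C:\ u_C\ge0,\ \ \sum_{C\ni a}u_C\le1\text{ for all } a\in[k]\Big\}.
\end{aligned}
\end{equation}
Every basis meets every cocircuit, so $\tau\le m$.
The second program describes constructions in the style of \eqref{example}, in which the points of each cocircuit share one building block.
The first program will be used to bound the number of flats.

\section{Two-step decomposition method}
\label{sec:method}

Choose one copy $\omega=(z_1,\dots,z_k)$ in each $M$-flat, and let $\Omega$ be the set of chosen copies, assumed non-empty.
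Then $|\Omega|=N_M(P)$, and $\omega\in\Omega$ is determined by its points at any basis of $M$.
The method is summarized in Table \ref{table}.
Step 1 puts a distribution on $\Omega$ under which different positions of a copy are only weakly dependent, apart from what they share exactly.
Step 2 converts the shared information into subspaces of small dimension.

\begin{table}[t]
\centering
\fbox{\begin{minipage}{5.5in}
\begin{itemize}
\item[1.] Choose a distribution on the copies by maximizing its entropy plus a small multiple of the entropies of the common parts $y_T$, $T\subseteq[k]$.
\item[2.] Attach a positive semidefinite matrix $\Gamma_T$ to each value of $y_T$ by minimizing a weighted sum of log-determinants. The ranges of these matrices serve as building blocks.
\end{itemize}
\end{minipage}}
\caption{\label{table}Two-step decomposition method.}
\end{table}

Throughout, $S$, $S'$ and $T$ denote non-empty subsets of $[k]$, $H$ denotes Shannon entropy, logarithms are natural, and $\preceq$ is the semidefinite order.
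We fix $0<\beta\le2^{-k}$.

\subsection{Step 1}
\label{sec:step1}

Let $\Omega'\subseteq\Omega$ be non-empty.
Join two copies in $\Omega'$ when they have the same point at some position $a\in T$, and let $y_T^{\Omega'}(\omega)$ be the connected component of $\omega$.
This is the common part of the variables $z_a$, $a\in T$, in the sense of \citet{GK73}:
a function on $\Omega'$ is a function of $y_T^{\Omega'}$ if and only if, for each $a\in T$, it is a function of $z_a$.
In particular, $y_T^{\Omega'}$ takes at most $n$ values, $y_{\{a\}}^{\Omega'}$ can be identified with $z_a$, and $y_T^{\Omega'}$ is a function of $y_S^{\Omega'}$ when $S\subseteq T$.

Step 1 maximizes
\begin{equation}
\label{step1}
\Psi(\Omega',\nu)\;=\;H(\nu)+\beta\sum_T H_\nu\big(y_T^{\Omega'}\big)
\end{equation}
over all $\Omega'$ and all distributions $\nu$ on $\Omega'$.
A maximizer $(\Omega',\mu)$ exists, because there are finitely many sets $\Omega'$ and $\Psi$ is continuous in $\nu$.
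Shrinking $\Omega'$ refines the common parts, so we may assume that $\Omega'$ is the support of $\mu$.
From now on, $\omega$ has distribution $\mu$ and $y_T=y_T^{\Omega'}$.

\subsection{Step 2}
\label{sec:step2}

Let $\Lambda>0$, and set $\Gamma_{\{a\}}=\Lambda\, z_az_a^*$.
For each $T$ with $|T|\ge2$, let $\Gamma_T=\Gamma_T(y_T)$ be a positive semidefinite $d\times d$ matrix that depends on $\omega$ only through $y_T$.
Define
\[
V_S\;=\;I+\sum_{T\supseteq S}\Gamma_T,
\qquad
V_S^+\;=\;I+\sum_{T\supsetneq S}\Gamma_T .
\]
Both are functions of $y_S$.
Step 2 chooses the matrices $\Gamma_T$ with $|T|\ge2$ to minimize
\begin{equation}
\label{step2}
\Phi\;=\;\sum_S w_{|S|}\,\E\big[\log\det V_S-\log\det V_S^+\big],
\end{equation}
where the weights $1=w_1>w_2>\dots>w_k>0$ are given by \eqref{weights} in the Appendix.

\begin{remark}
{\em Related techniques.}
Optimizing an entropy functional in order to reach a rigid situation is central to \citet{GGMT25}.
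The link between the expansion of small sets and the number and size of the leading eigenfunctions, which we use to analyze Step 1, comes from \citet{ABS15} and \citet{BBHKSZ12}.
Step 2 is related to the changes of basis of \citet{Ba98} and \citet{Fo02}, which \citet{DSW17} combined with clustering to study linear dependencies.
It differs from them in that it makes a separate low-rank change for every value of every common part, and determines all of the changes at once.
\end{remark}

\section{Theoretical properties}
\label{sec:theory}

We give an upper bound on the number of $M$-flats and show that it is attained up to a factor $n^{o(1)}$.

{\em Notation.}
Let
\[
D\;=\;\exp\big((\log\log n)^k\big),
\]
and note that $D=n^{o(1)}$ for fixed $k$.
The only condition imposed on the points is the following.

\begin{assumption}
\label{ass}
The set $P$ has at most $n$ points, and every flat of rank at most $D$ contains at most $s$ of them, where $s\ge1$.
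\end{assumption}

\begin{theorem}
\label{thm:upper}
Let $M$ be a pattern of rank $m$ on $k$ elements, let $\tau$ be given by \eqref{tau}, and let $\epsilon>0$.
There is $n_0=n_0(k,\epsilon)$ such that, for all $n\ge n_0$ and all $d$, every set $P$ satisfying Assumption \ref{ass} has
\[
N_M(P)\;\le\;n^{\tau+\epsilon}\,s^{m-\tau}.
\]
\end{theorem}

\begin{remark}
{\em Comparison with earlier bounds.}
\citet{DSW14} show that if $\delta n^2$ pairs among $n$ points lie on $3$-rich lines, then at least $\delta n/6$ points lie in a flat of dimension $O(1/\delta)$.
Under Assumption \ref{ass}, this bounds the number of $r$-rich lines by $O(n^2/D+n\,s)$, which is $n^{2-o(1)}$ however small $s$ is.
The bounds of \citet{DG15}, \citet{HS16} and \citet{Za16} are at least quadratic in $n$ when $r$ and $d$ are fixed.
For $s=n^{o(1)}$, Theorem \ref{thm:upper} lowers the exponent from $2$ to $r/(r-1)$.
\end{remark}

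\begin{remark}
{\em Coefficients and fields.}
The threshold $n_0$ does not depend on the coefficients of the dependencies within the copies.
These coefficients only affect the parameter $\Lambda$ of Step 2, on which none of the bounds on ranks or probabilities depend.
The theorem holds over every field of characteristic zero, because the coordinates of $P$ generate a subfield that embeds in $\C$.
\end{remark}

The next theorem shows that neither exponent can be reduced.

\begin{theorem}
\label{thm:lower}
Let $M$ be a pattern and let $\epsilon>0$.
For all sufficiently large $n$ and all $s$ with $n^\epsilon\le s\le n$, there is a set $P$ satisfying Assumption \ref{ass} with
\[
N_M(P)\;\ge\;n^{\tau-\epsilon}\,s^{m-\tau}.
\]
If $M$ is representable over $\mathbb{Q}$, then $P$ can be chosen to have rational coordinates.
\end{theorem}

\section{Application to rich lines and other patterns}
\label{sec:application}

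\subsection{Rich lines}

For $r$ points on a line, the cocircuits are the complements of single points.
The choices $\theta_a=u_C=1/(r-1)$ are feasible in \eqref{tau}, so $\tau=r/(r-1)$.
Theorems \ref{thm:upper} and \ref{thm:lower} therefore give the following result.

\begin{corollary}
\label{cor}
Let $r\ge3$, $\epsilon>0$ and $n\ge n_0(r,\epsilon)$.
If $n$ points in $\C^d$ have at most $s$ points in every affine flat of dimension less than $\exp((\log\log n)^r)$, then they determine at most
\[
n^{\frac{r}{r-1}+\epsilon}\;s^{\frac{r-2}{r-1}}
\]
$r$-rich lines.
Both exponents are optimal, already for real points.
\end{corollary}

Read in the other direction, the corollary is an inverse theorem.
Any $n$ points with $n^{r/(r-1)+\delta}$ $r$-rich lines have $n^{\delta(r-1)/(r-2)-o(1)}$ points in a flat of dimension at most $\exp((\log\log n)^r)$.
By \eqref{example}, no positive power of $n$ is forced at $\delta=0$.

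\begin{remark}
\label{rem:dimension}
{\em Dimension of the flats.}
The dimension in Corollary \ref{cor} cannot be replaced by $o(\log n)$.
Consider the grid $\{1,\dots,q\}^d$ with $n=q^d$ points.
At least $(q^2/(r-1))^d$ ordered pairs of grid points are congruent modulo $r-1$ in every coordinate.
Each such pair of distinct points spans an $r$-rich line, and a line contains at most $q^2$ pairs.
For any $\eta>0$, a large fixed $q$ thus gives $n^{2-\eta}$ rich lines as $d\to\infty$.
However, a flat of dimension $j=o(\log n)$ contains at most $q^j=n^{o(1)}$ grid points.
\end{remark}

\subsection{Flats of higher rank}

Suppose that $s=n^{o(1)}$.
For $k$ points in general position in a flat of rank $m$, the cocircuits are all sets of size $k-m+1$.
The extremal number of such flats is therefore $n^{k/(k-m+1)+o(1)}$.
In particular, the exponent is $k/2$ for minimally dependent $k$-tuples, and $k/(k-2)$ for planes containing $k$ points with no three collinear.

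For the cycle matroid of the complete graph on $j\ge3$ vertices, every cocircuit has at least $j-1$ elements, and the $j$ stars are cocircuits that cover each element twice.
Hence $\tau=j/2$.
The case $j=5$ shows that the extremal number of three-dimensional flats spanned by a Desargues configuration is $n^{5/2+o(1)}$.

\section{Discussion}
\label{sec:discussion}

Theorems \ref{thm:upper} and \ref{thm:lower} determine the exponents of $n$ and $s$ for every pattern.
Three questions remain open.

The first concerns the dimension of the flats.
For rich lines, the smallest admissible threshold is at least of order $\log n$ by Remark \ref{rem:dimension}, and at most $\exp((\log\log n)^r)$ by Corollary \ref{cor}.
We have not closed this gap.
It arises because each of the $k-1$ levels of Step 2 raises the previous bound on the ranks to a power of order $\log\log n$.

The second concerns patterns whose size grows with $n$.
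A bound that is sharp jointly in $r$ and $d$ would connect Corollary \ref{cor} with the results of \citet{DG15}, \citet{HS16} and \citet{Za16}.

The third concerns positive characteristic.
Step 1 is purely combinatorial, but Step 2 relies on positive definite matrices, and we do not know whether Theorem \ref{thm:upper} holds over finite fields.

\appendix

\section{Proofs}

Appendix \ref{app:upper} establishes the upper bound and Appendix \ref{app:lower} the lower bound.

\subsection{Proof of Theorem \ref{thm:upper}}
\label{app:upper}

The proof rests on six lemmas.
The first two describe the distribution chosen in Step 1, and the other four analyze Step 2.
We assume that $n\ge16$, so that $\log\log n\ge1$.
When $T$ and a value $t$ of $y_T$ are fixed, $\mu_t$ and $\E_t$ denote probability and expectation conditional on $y_T=t$.

\begin{lemma}
\label{lem:sets}
The distribution $\mu$ satisfies $H(\mu)\ge\log|\Omega|-2^k\beta\log n$.
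Moreover, let $T=S\cup S'$ and let $t$ be a value of $y_T$.
If the event $\cA$ is determined by $y_S$, the event $\cB$ is determined by $y_{S'}$, and $\mu_t(\cA),\mu_t(\cB)\le u\le1$, then
\[
\mu_t(\cA\cap\cB)\;\le\;5\,u^{1+\beta/2}.
\]
\end{lemma}

\begin{proof}
Write $\Psi^\star$ for the maximum of \eqref{step1}.
The uniform distribution on $\Omega$ shows that $\Psi^\star\ge\log|\Omega|$.
Since $H(y_T)\le\log n$ for each $T$, the first claim follows.

The distribution $\mu$ is a maximizer in the relative interior of the simplex on $\Omega'$.
Hence the function
\[
\omega\;\longmapsto\;-\log\mu(\omega)-\beta\sum_{S''}\log\mu\big(y_{S''}=y_{S''}(\omega)\big)
\]
is constant on $\Omega'$, where $S''$ runs over the non-empty subsets of $[k]$.
The constant is its mean under $\mu$, which is $\Psi^\star$.
Let $\nu$ be any distribution on $\Omega'$, and let $\nu_{S''}$ and $\mu_{S''}$ be the laws of $y_{S''}$ under $\nu$ and $\mu$.
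Averaging the function under $\nu$ gives
\[
\Psi(\Omega',\nu)
\;=\;\Psi^\star-\KL{\nu}{\mu}-\beta\sum_{S''}\KL{\nu_{S''}}{\mu_{S''}}
\;\ge\;\Psi^\star-2\,\KL{\nu}{\mu},
\]
by the data processing inequality and $2^k\beta\le1$.
Now let $\Omega''$ be the support of $\nu$, and let $U$ be a function on $\Omega''$ that is a function of $z_a$ for each $a\in T$.
Passing from $\Omega'$ to $\Omega''$ refines every common part, and $y_T^{\Omega''}$ determines $(y_T,U)$.
Therefore $\Psi^\star\ge\Psi(\Omega'',\nu)\ge\Psi(\Omega',\nu)+\beta H_\nu(U\mid y_T)$, that is,
\begin{equation}
\label{exchange}
\beta\,H_\nu(U\mid y_T)\;\le\;2\,\KL{\nu}{\mu}.
\end{equation}

Since $y_T$ is a function of $y_S$ and of $y_{S'}$, we may assume that $\cA$ and $\cB$ are contained in $\{y_T=t\}$.
Put $q=\mu_t(\cA\cap\cB)$.
The claim is trivial if $q=0$ or $u\ge1/4$, so assume that $q>0$ and $u<1/4$.
Let $\nu$ agree with $\mu$ outside $\{y_T=t\}$, and let its conditional distribution on this event be
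\[
u\;\mu_t(\,\cdot\mid\cA\cap\cB)+(1-u)\;\mu_t(\,\cdot\mid\cA^c\cap\cB^c).
\]
On the support of $\nu$, the indicators of $\cA$ and $\cB$ coincide.
Their common value $U$ is thus a function of $z_a$ for each $a\in S\cup S'$.
With $\pi=\mu(y_T=t)$, we have $H_\nu(U\mid y_T)\ge\pi\,u\log(1/u)$.
Since $\mu_t(\cA^c\cap\cB^c)\ge1-2u$, we also have
\[
\KL{\nu}{\mu}
\;\le\;\pi\Big[u\log\frac uq+(1-u)\log\frac{1-u}{1-2u}\Big]
\;\le\;\pi\,u\Big[\log\frac uq+\frac32\Big].
\]
Substituting into \eqref{exchange} gives $q\le e^{3/2}\,u^{1+\beta/2}$.
\end{proof}

For $0<\rho\le1$, define
\[
R(\rho)\;=\;e\,(c_1/\rho)^{4l},
\qquad\text{where}\quad
c_1=432/\beta^2,
\quad
l=\lceil3\beta^{-1}\log\log n\rceil.
\]

\begin{lemma}
\label{lem:matrices}
Let $T=S\cup S'$ and let $t$ be a value of $y_T$.
Let $A=A(y_S)$ and $B=B(y_{S'})$ be Hermitian matrices such that, on $\{y_T=t\}$, we have $0\preceq A,B\preceq I$ and $\tr A,\tr B\le\Delta$.
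If $\E_tA\preceq\lambda I$, then for all $0<\rho\le1$,
\[
\E_t\tr(AB)\;\le\;\Delta\Big(\rho+\sqrt{\lambda\,R(\rho)}\Big).
\]
\end{lemma}

\begin{proof}
All norms of functions refer to $\mu_t$.
Put $\gamma=\beta/10$.

{\em A norm inequality.}
Let $\cA$ and $\cB$ be determined by $y_S$ and $y_{S'}$, and let $u_1\le u_2$ be their two conditional probabilities.
Then $\mu_t(\cA\cap\cB)$ is at most $u_1$, and at most $5u_2^{1+\beta/2}$ by Lemma \ref{lem:sets}.
Take the geometric mean of these bounds with weights $(2+\beta)/(4+\beta)$ and $2/(4+\beta)$.
Since $(2+\beta)/(4+\beta)\ge1/2+\gamma$, we obtain
\begin{equation}
\label{restricted}
\mu_t(\cA\cap\cB)\;\le\;3\,\big(\mu_t(\cA)\,\mu_t(\cB)\big)^{1/2+\gamma}.
\end{equation}
Let $p=2/(1+\gamma)$.
For any function $f$, Markov's inequality gives
\[
\int_0^\infty\mu_t(|f|>x)^{1/2+\gamma}\,dx
\;\le\;\frac{1+2\gamma}{\gamma}\,\norm f_p
\;\le\;\frac{12}{\beta}\,\norm f_p.
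\]
Integrating \eqref{restricted} over level sets shows that $\E_t|f(y_S)\,g(y_{S'})|\le c_1\norm f_p\norm g_p$.

Let $Gg=\E_t[g\mid y_S]$ act on real functions of $y_{S'}$, with adjoint $G^*f=\E_t[f\mid y_{S'}]$.
By duality, both operators have norm at most $c_1$ from $L^p$ to $L^{Kp}$, where $K=(1+\gamma)/(1-\gamma)\ge e^{2\gamma}$.
For $q\ge p$, Jensen's inequality gives $|Gg|^{q/p}\le G|g|^{q/p}$, and likewise for $G^*$.
Hence both have norm at most $c_1$ from $L^q$ to $L^{Kq}$, for every $q\ge2$.

{\em Few large eigenvalues.}
Let $e_1,\dots,e_R$ be orthonormal eigenfunctions of $GG^*$ that span the eigenspaces with eigenvalues at least $\rho^2$.
Every $f$ in their span equals $(GG^*)^l\tilde f$ for some $\tilde f$ with $\norm{\tilde f}_2\le\rho^{-2l}\norm f_2$.
Thus
\[
\norm f_q\;\le\;(c_1/\rho)^{2l}\,\norm f_2,
\qquad\text{where}\quad q=2K^{2l}\ge2\log n.
\]
Fix a value $y$ of $y_S$ with conditional probability $\pi(y)>0$, and put $F(y)=\sum_je_j(y)^2$.
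The function $f=\sum_je_j(y)\,e_j$ has $f(y)=F(y)$ and $\norm f_2^2=F(y)$.
It follows that $F(y)\le(c_1/\rho)^{4l}\,\pi(y)^{-2/q}$.
Since $y_S$ takes at most $n$ values,
\[
R\;=\;\sum_y\pi(y)\,F(y)
\;\le\;(c_1/\rho)^{4l}\sum_y\pi(y)^{1-2/q}
\;\le\;(c_1/\rho)^{4l}\,n^{2/q}
\;\le\;R(\rho).
\]

{\em Conclusion.}
Regard $A$ and $B$ as functions with values in the real Hilbert space of Hermitian matrices.
Their squared $L^2$-norms are at most $\Delta$.
Write $A=A_1+A_2$, where $A_1=\sum_je_jX_j$ and $X_j=\E_t[e_jA]$.
Then $\norm{G^*A_2}_2\le\rho\sqrt\Delta$, so $\E_t\tr(A_2B)\le\rho\Delta$.
Two applications of the Cauchy--Schwarz inequality give
\[
\big(\tr X_j^2\big)^2
\;=\;\big(\E_t[e_j\tr(AX_j)]\big)^2
\;\le\;\E_t\big[\tr A\cdot\tr(AX_j^2)\big]
\;\le\;\Delta\,\lambda\,\tr X_j^2.
\]
Therefore $\norm{A_1}_2^2\le R\Delta\lambda$, and $\E_t\tr(A_1B)\le\Delta\sqrt{R\lambda}$.
\end{proof}

We now specify the weights of Step 2, together with rank thresholds $\Delta_j$.
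Let $c_2=2^{k^2}$ and $w_1=1$, and define recursively
\begin{equation}
\label{weights}
\Delta_j=\frac{2^{k+1}c_2}{\beta\,w_j}\quad(j\ge1),
\qquad
\rho_j=\frac{\beta}{2^{4k+4}\,\Delta_{j-1}},
\qquad
w_j=\frac{\rho_j^2\,w_{j-1}}{R(\rho_j)}\quad(j\ge2).
\end{equation}
The weights decrease and the thresholds increase.
The number $\Delta_1$ depends only on $k$ and $\beta$, and $\Delta_j=\Delta_{j-1}R(\rho_j)/\rho_j^2$.
Hence $\log\Delta_j=O(\log\log n)\cdot\log\Delta_{j-1}$, and so $\log\Delta_k=O((\log\log n)^{k-1})$, with constants depending on $k$ and $\beta$.
Consequently,
\begin{equation}
\label{dimension}
2^k\Delta_k\;\le\;D
\qquad\text{for all } n\ge n_0(k,\beta).
\end{equation}

For $S\subsetneq T$, define
\[
\Pi_S=(V_S^+)^{-1}-V_S^{-1},
\qquad
A_{S,T}=V_T^{1/2}\,\Pi_S\,V_T^{1/2}.
\]
The matrix $A_{S,T}$ is a function of $y_S$.
Since $V_S\succeq V_S^+\succeq V_T$ and $\Pi_S=(V_S^+)^{-1}\Gamma_SV_S^{-1}$, we have
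\begin{equation}
\label{contraction}
0\preceq A_{S,T}\preceq I,
\qquad
\tr A_{S,T}\le\rank\Gamma_S.
\end{equation}

\begin{lemma}
\label{lem:kkt}
For every $\Lambda>0$, the objective \eqref{step2} has a minimizer.
At any minimizer, for all $S\subsetneq T$,
\[
\E[A_{S,T}\mid y_T]\;\preceq\;\frac{w_{|T|}}{w_{|S|}}\,I,
\]
and for all $T$,
\[
\E[\rank\Gamma_T]\;\le\;\frac{c_2}{w_{|T|}}.
\]
\end{lemma}

\begin{proof}
The objective is a continuous function of finitely many matrices, and all of its terms are non-negative.
Suppose that the matrices are unbounded along some sequence, and let $T$ be maximal under inclusion such that $\Gamma_T$ is unbounded.
Then $V_T^+$ is bounded, while $\log\det V_T\ge\log(1+\norm{\Gamma_T})$.
So the objective is unbounded along the sequence.
Its sublevel sets are therefore compact, and a minimizer exists.

Fix $T$ with $|T|\ge2$ and a value $t$ of $y_T$.
On $\{y_T=t\}$, the matrix $\Gamma_T(t)$ enters $V_S$ for $S\subseteq T$ and $V_S^+$ for $S\subsetneq T$, and it enters nowhere else.
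The gradient of $\Phi$ with respect to $\Gamma_T(t)$ is thus $\mu(y_T=t)\,Z$, where
\[
Z\;=\;w_{|T|}\,V_T^{-1}-\sum_{S\subsetneq T}w_{|S|}\,\E_t\Pi_S.
\]
Optimality over the positive semidefinite cone gives $Z\succeq0$ and $Z\,\Gamma_T(t)=0$.
Let $Y=\sum_{S\subsetneq T}w_{|S|}\,\E_tA_{S,T}$, so that $V_T^{1/2}ZV_T^{1/2}=w_{|T|}I-Y$.
The first condition gives $Y\preceq w_{|T|}I$, which implies the first claim.
The second shows that the positive semidefinite matrix $Y$ has eigenvalue $w_{|T|}$ with multiplicity at least $\rank\Gamma_T(t)$.
By \eqref{contraction},
\[
w_{|T|}\rank\Gamma_T(t)\;\le\;\tr Y\;\le\;\sum_{S\subsetneq T}w_{|S|}\,\E_t\rank\Gamma_S.
\]
Average over $t$.
Since $w_1\rank\Gamma_{\{a\}}=1$, induction on $|T|$ gives $w_{|T|}\,\E\rank\Gamma_T\le2^{k(|T|-1)}\le c_2$.
\end{proof}

From now on, the matrices $\Gamma_T$ form a minimizer.
We interpret them in the Hilbert space
\[
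\cH\;=\;\C^d\oplus\bigoplus_T\C^d,
\]
which has one slot labelled $0$ and one slot for each $T$.
For a given $\omega$, let $L_T\subseteq\cH$ consist of the vectors with $\Gamma_T^{1/2}g$ in slot $0$, with $-g$ in slot $T$, and with zero elsewhere, where $g\in\C^d$.
Put
\[
L_{\supseteq S}=\sum_{T\supseteq S}L_T,
\qquad
L_{\supsetneq S}=\sum_{T\supsetneq S}L_T.
\]
Let $Q_S$ be the orthogonal projection onto the orthogonal complement of $L_{\supsetneq S}$ in $L_{\supseteq S}$.
Downward induction on $S$ shows that
\begin{equation}
\label{span}
L_{\supseteq S}\;=\;\sum_{T\supseteq S}\range Q_T.
\end{equation}

\begin{lemma}
\label{lem:lift}
If $S\subsetneq S'$, then $Q_SQ_{S'}=0$.
If neither of $S$ and $S'$ contains the other and $T=S\cup S'$, then $\tr(Q_SQ_{S'})=\tr(A_{S,T}A_{S',T})$.
\end{lemma}

\begin{proof}
If $S\subsetneq S'$, then $\range Q_{S'}\subseteq L_{\supsetneq S}$, which proves the first claim.

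For a family $\cU$ of non-empty subsets of $[k]$, let $J_\cU$ be the coordinate projection onto slot $0$ and the slots in $\cU$.
Let $\ell_\cU:\C^d\to\cH$ send $\xi$ to the vector with $\xi$ in slot $0$ and $\Gamma_{T'}^{1/2}\xi$ in each slot $T'\in\cU$.
Within the range of $J_\cU$, the orthogonal complement of $\sum_{T'\in\cU}L_{T'}$ is the range of $\ell_\cU$.
Moreover, $\ell_\cU^*\ell_\cU=I+\sum_{T'\in\cU}\Gamma_{T'}$.
Using the subscripts $\supseteq S$ and $\supsetneq S$ for the corresponding families, we obtain
\[
Q_S\;=\;\big(J_{\supseteq S}-\ell_{\supseteq S}V_S^{-1}\ell_{\supseteq S}^*\big)
-\big(J_{\supsetneq S}-\ell_{\supsetneq S}(V_S^+)^{-1}\ell_{\supsetneq S}^*\big).
\]
If $T\supsetneq S$, then $J_{\supseteq T}\,\ell_{\supseteq S}=J_{\supseteq T}\,\ell_{\supsetneq S}=\ell_{\supseteq T}$ and $J_{\supseteq T}(J_{\supseteq S}-J_{\supsetneq S})=0$.
Hence
\[
J_{\supseteq T}\,Q_S\,J_{\supseteq T}\;=\;\ell_{\supseteq T}\,\Pi_S\,\ell_{\supseteq T}^*.
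\]
In the situation of the second claim, this holds for both $S$ and $S'$.
Also $Q_S=J_{\supseteq S}Q_SJ_{\supseteq S}$, the same is true for $S'$, and $J_{\supseteq S}J_{\supseteq S'}=J_{\supseteq T}$.
Therefore
\[
\tr(Q_SQ_{S'})
=\tr\big(Q_SJ_{\supseteq T}Q_{S'}J_{\supseteq T}\big)
=\tr(\Pi_SV_T\Pi_{S'}V_T)
=\tr(A_{S,T}A_{S',T}).\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:good}
For every $\Lambda>0$, there is an event $\cG$ with $\mu(\cG)\ge1-\beta$ on which $\rank\Gamma_S\le\Delta_{|S|}$ for all $S$, and on which
\begin{equation}
\label{riesz}
\sum_S\norm{p_S}^2\;\le\;2\,\Big\lVert\sum_Sp_S\Big\rVert^2
\qquad\text{whenever } p_S\in\range Q_S\text{ for all } S.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_S$ be the indicator of $\rank\Gamma_S\le\Delta_{|S|}$, which is a function of $y_S$.
By Lemma \ref{lem:kkt} and Markov's inequality, $\mu(\chi_S=0)\le\beta/2^{k+1}$.
So all $\chi_S$ equal one, except with probability at most $\beta/2$.

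Suppose that neither of $S$ and $S'$ contains the other, and let $T=S\cup S'$ and $j=|T|$.
Then $|S|,|S'|\le j-1$.
By \eqref{contraction} and Lemma \ref{lem:kkt}, the matrices $A=\chi_SA_{S,T}$ and $B=\chi_{S'}A_{S',T}$ satisfy the hypotheses of Lemma \ref{lem:matrices} for every value of $y_T$, with $\Delta=\Delta_{j-1}$ and $\lambda=w_j/w_{j-1}$.
Take $\rho=\rho_j$, so that $\lambda R(\rho)=\rho^2$ by \eqref{weights}.
Together with Lemma \ref{lem:lift}, this gives
\[
\E\big[\chi_S\,\chi_{S'}\tr(Q_SQ_{S'})\big]
\;\le\;2\,\Delta_{j-1}\,\rho_j
\;=\;\beta\,2^{-4k-3}.
\]
The random variable in brackets thus exceeds $2^{-2k-2}$ with probability at most $\beta\,2^{-2k-1}$.
There are at most $4^k$ pairs $(S,S')$, so these events have total probability at most $\beta/2$.

Let $\cG$ be the event that none of the exceptions occurs.
On $\cG$, all $S\ne S'$ satisfy
\[
\norm{Q_SQ_{S'}}\;\le\;\sqrt{\tr(Q_SQ_{S'})}\;\le\;2^{-k-1}.
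\]
Hence
\[
\Big\lVert\sum_Sp_S\Big\rVert^2
\;\ge\;\sum_S\norm{p_S}^2-2^{-k-1}\Big(\sum_S\norm{p_S}\Big)^2
\;\ge\;\frac12\sum_S\norm{p_S}^2.\qedhere
\]
\end{proof}

For $a\in[k]$, let $y^{(a)}=(y_C)_{C\ni a}$ collect the common parts of the cocircuits that contain $a$.
Note that $y^{(a)}$ is a function of $z_a$.
The next lemma shows that, conversely, it leaves few possibilities for $z_a$.

\begin{lemma}
\label{lem:list}
If Assumption \ref{ass} and \eqref{dimension} hold, then for every $a\in[k]$,
\[
H\big(z_a\mid y^{(a)}\big)\;\le\;\log s+\log2+\beta\log n.
\]
\end{lemma}

\begin{proof}
Let $\cF_a$ be the family of sets $T\ni a$ such that $a$ is not in the closure of $[k]\setminus T$ in $M$.
This family is closed under taking supersets.
Define
\[
W_a\;=\;\sum_{T\in\cF_a}\range\Gamma_T.
\]
For $T\in\cF_a$, the set $[k]\setminus T$ is contained in a hyperplane of $M$ that avoids $a$.
The complement of this hyperplane is a cocircuit $C$ with $a\in C\subseteq T$, and $y_T$ is a function of $y_C$.
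So $W_a$ is a function of $y^{(a)}$.
On $\cG$, its dimension is at most $2^k\Delta_k\le D$.

We claim that $z_a$ is close to $W_a$ on $\cG$.
For $b\in[k]$, let $v_b\in L_{\{b\}}$ be the vector with $\sqrt\Lambda\,z_b$ in slot $0$ and $-z_b$ in slot $\{b\}$.
By \eqref{span}, we can write
\[
v_b=\sum_{S\ni b}p_{b,S},
\qquad p_{b,S}\in\range Q_S.
\]
Let $S\ni a$ with $S\notin\cF_a$.
Since $\omega$ is a copy of $M$, there is a relation $\sum_b\alpha_bz_b=0$ with $\alpha_a=1$ and with $\alpha_b=0$ for all other $b\in S$.
There are finitely many triples $(\omega,S,a)$, so these relations can be chosen with $\norm\alpha\le c_P$, where $c_P$ does not depend on $\Lambda$.
The vector $\sum_b\alpha_bv_b$ vanishes in slot $0$ and therefore has norm $\norm\alpha$.
It equals $\sum_{S'}\sum_{b\in S'}\alpha_b\,p_{b,S'}$, and the term with $S'=S$ is $p_{a,S}$.
By \eqref{riesz},
\[
\norm{p_{a,S}}\;\le\;\sqrt2\,c_P.
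\]
If instead $S\in\cF_a$, then $p_{a,S}\in L_{\supseteq S}$, so its component in slot $0$ lies in $\sum_{T\supseteq S}\range\Gamma_T\subseteq W_a$.
Reading off slot $0$ of $v_a$, we conclude that on $\cG$,
\begin{equation}
\label{close}
\mathrm{dist}(z_a,W_a)\;\le\;2^k\sqrt2\,c_P/\sqrt\Lambda.
\end{equation}

Since $P$ is finite, there is $\kappa>0$ such that, for every subspace $W$, the points of $P$ within distance $\kappa$ of $W$ span a space of dimension at most $\dim W$.
Indeed, it suffices that $\kappa\sqrt n$ be smaller than the least singular value of every matrix whose columns are linearly independent points of $P$.
The distribution $\mu$ and the common parts do not depend on $\Lambda$, so we may choose $\Lambda$ such that the bound \eqref{close} is at most $\kappa$.

Given $y^{(a)}$, list the points of $P$ within distance $\kappa$ of $W_a$ if $\dim W_a\le D$, and list no points otherwise.
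By Assumption \ref{ass}, the list has at most $s$ entries.
It contains $z_a$ on $\cG$, and hence with probability at least $1-\beta$.
Conditioning on whether $z_a$ is on the list gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may assume that $\epsilon\le1$.
Take $\beta=\epsilon/2^{k+2}$, and let $n$ be large enough for \eqref{dimension}.

Let $\theta$ attain the minimum in \eqref{tau}.
We claim that $\sum_{a\in F}\theta_a\le\rank_M(F)$ for all $F\subseteq[k]$.
A cocircuit that meets $F$ meets every basis of $F$, since its complement is closed.
Replacing $\theta$ on $F$ by the indicator of a basis of $F$ thus preserves feasibility, and the claim follows from optimality.
By the matroid polytope theorem \citep{Ed70}, a non-negative vector satisfying these inequalities is a convex combination of indicators of independent sets.
Extending each independent set to a basis gives a convex combination $\varphi$ of indicators of bases such that
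\[
\varphi_a\ge\theta_a\quad\text{for all } a,
\qquad
\sum_a\varphi_a=m.
\]

Let $y=(y_C)_C$ collect the common parts of all cocircuits, and let $\sigma_a=H(z_a\mid y^{(a)})$.
Shearer's inequality \citep{CGFS86} states that the entropy of a random vector is at most a weighted sum of entropies of subvectors, provided that the weights are non-negative and each coordinate receives total weight at least one.
Here the coordinate $y_C$ appears in $y^{(a)}$ for all $a\in C$, and $\sum_{a\in C}\theta_a\ge1$.
Since $y^{(a)}$ is a function of $z_a$,
\[
H(y)\;\le\;\sum_a\theta_a\,H\big(y^{(a)}\big)
\;=\;\sum_a\theta_a\,\big(H(z_a)-\sigma_a\big)
\;\le\;\tau\log n-\sum_a\theta_a\sigma_a.
\]
The points at any basis $\mathcal{I}$ of $M$ determine $\omega$, so $H(\omega\mid y)\le\sum_{a\in\mathcal{I}}\sigma_a$.
Averaging over bases gives $H(\omega\mid y)\le\sum_a\varphi_a\sigma_a$.
Adding the two bounds and using Lemma \ref{lem:list},
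\[
H(\mu)\;\le\;\tau\log n+\sum_a(\varphi_a-\theta_a)\,\sigma_a
\;\le\;\tau\log n+(m-\tau)\,(\log s+\log2+\beta\log n).
\]
By Lemma \ref{lem:sets},
\[
\log N_M(P)\;\le\;\tau\log n+(m-\tau)\log s+(2^k+k)\,\beta\log n+k\log2.
\]
Each of the last two terms is at most $(\epsilon/2)\log n$ once $n$ is large in terms of $k$ and $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
\label{app:lower}

The construction extends \eqref{example}, with the sizes of the blocks chosen by linear programming as in \citet{FK98}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The representations of $M$ are described by polynomial equations and inequations over $\mathbb{Q}$.
By the Nullstellensatz, $M$ has a representation $v_1,\dots,v_k\in\mathbb{K}^m$ over a number field $\mathbb{K}$.
We take $\mathbb{K}=\mathbb{Q}$ when possible, and we scale the vectors so that their entries lie in the ring of integers $\mathcal{O}$.
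Let $g$ be the number of cocircuits.
For each cocircuit $C$, choose a linear form $f_C$ over $\mathbb{K}$ such that $f_C(v_a)\ne0$ exactly when $a\in C$.
These forms span the dual space, because they include non-zero multiples of the forms dual to any basis of $M$.

Let $(u_C)$ attain the maximum in \eqref{tau}.
For $h\ge1$, put $q_C=\lceil h^{u_C}\rceil$.
For an integer $J\ge1$, let $\mathcal{J}\subset\mathcal{O}$ consist of the elements whose coordinates in a fixed integral basis lie in $\{1,\dots,J\}$, and put $\sigma=|\mathcal{J}|=J^{[\mathbb{K}:\mathbb{Q}]}$.
Take a space with basis $e_0$ and $e_{C,i}$, $1\le i\le q_C$.
For every choice of indices $(i_C)$ and every $\xi\in\mathcal{J}^m$, define a linear map on $\C^m$ by
\[
\phi(v)\;=\;(\xi^\top v)\,e_0+\sum_Cf_C(v)\,e_{C,i_C}.
\]
Let $P$ consist of all projective points $\phi(v_a)$ obtained in this way.

{\em Number of flats.}
The sum over $C$ is already an injective function of $v$, so $(\phi(v_1),\dots,\phi(v_k))$ is a copy of $M$.
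The image of $\phi$ determines the indices $(i_C)$ through its support.
It then determines $\xi$, because it is the graph of a linear form over the image of that injective function.
Different choices thus give different $M$-flats, and
\[
N_M(P)\;\ge\;\sigma^m\prod_Cq_C\;\ge\;\sigma^m\,h^\tau.
\]

{\em Number of points.}
For fixed $a$, the coefficient $\xi^\top v_a$ takes $O(\sigma)$ values.
The remaining part of $\phi(v_a)$ depends only on the indices $i_C$ with $C\ni a$, and $\prod_{C\ni a}q_C\le2^gh$.
Hence $|P|\le c\,\sigma h$, where $c\ge1$ depends only on the chosen representation.

{\em Points in a flat.}
The points of $P$ in a flat of rank at most $D$ lie in the span of at most $D$ of them.
Together they therefore involve at most $gD$ of the vectors $e_{C,i}$.
After increasing $c$ if necessary, the flat contains at most $c\,\sigma\,(gD)^g$ points of $P$.

{\em Conclusion.}
Choose $J$ as large as possible subject to $c\,\sigma\,(gD)^g\le s$.
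Since $s\ge n^\epsilon$ and $D=n^{o(1)}$, such a $J$ exists for large $n$, and $\sigma\ge s\,n^{-o(1)}$.
Put $h=n/(c\,\sigma)$, which is at least $n/s\ge1$.
Then $P$ satisfies Assumption \ref{ass}, and for large $n$,
\[
N_M(P)\;\ge\;c^{-\tau}\,n^\tau\,\sigma^{m-\tau}\;\ge\;n^{\tau-\epsilon}\,s^{m-\tau}.\qedhere
\]
\end{proof}

\end{document}
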